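\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb, enumerate, url}
\usepackage[hidelinks]{hyperref}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\OO{{\mathcal O}}
\def\Qtr{{\mathbb Q^{\operatorname{tr}}}}
\def\Qab{{\mathbb Q^{\operatorname{ab}}}}
\def\Zab{{\mathbb Z^{\operatorname{ab}}}}
\def\iffdef{\stackrel{\operatorname{def}}{\iff}}
\newcommand{\nm}[1]{\lVert #1\rVert}

\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\JR}{JR}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Definability and undecidability via two divisibility conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

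\begin{document}

\begin{abstract}
We give a short elementary proof of Springer's theorem that $\ZZ$ has a first-order definition in $\Zab$, the ring of all abelian algebraic integers.
The proof produces one parameter-free formula which defines $\ZZ$ in every ring of algebraic integers inside $\Qtr(i)$, where $\Qtr$ is the maximal totally real field, with no hypothesis on roots of unity.
In particular, the ring of integers of every totally real field is undecidable, as J.~Robinson conjectured.
The main step is to cut out any prescribed finite subset of $\ZZ$ by two divisibility conditions.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The motivating example}
Let $\Zab$ be the ring of integers of $\Qab$, the maximal abelian extension of $\QQ$.
The decision problem for this ring, discussed in \cite[\S6.3]{Koenigsmann14} and \cite[Rem.~2.13]{MRS24}, was recently settled by Springer.

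\begin{theorem}[{\cite[Thm.~1.1]{Springer26}}]\label{thm:Zab}
The ring $\Zab$ admits a first-order definition of $\ZZ$, and so it has undecidable first-order theory.
\end{theorem}

Let $\Qtr$ be the field of totally real algebraic numbers, so that $\Qab\subseteq\Qtr(i)$.
The general form of Springer's result \cite[Thm.~1.3]{Springer26} gives, for each $D\geq1$, a parameter-free formula defining $\ZZ$ in the ring of integers $\OO_L$ of every field $L\subseteq\Qtr(i)$ with $[L(e^{2\pi i/p}):L]\leq D$ for infinitely many primes $p$.
His proof first defines the roots of unity, using the units of a nonmaximal subring.
It then feeds them into a construction of Mazur, Rubin and Shlapentokh \cite{MRS24} and computes the resulting ring.
In general, both stages take place in auxiliary extension rings interpreted in $\OO_L$.

A second proof of Theorem~\ref{thm:Zab} is due to Mazur, Rubin and Shlapentokh \cite{MRS26}, who define $\ZZ$ uniformly in $\OO_L$ for all $L\subseteq\Qab$.
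They use units to pass to a totally real subring.
There they verify a criterion of J.~Robinson \cite{Robinson62} by means of a theorem of Bajpai, Das, Kedlaya and Mello, that the houses of cyclotomic integers are well ordered.

Our aim is a simpler proof.
It consists of an inequality for complex numbers, a comparison of two norms, and an induction.
It needs no unit groups, roots of unity, four-squares theorem or interpreted rings, and it proves the following statement, which contains all of the definability theorems for $\ZZ$ just described.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:main_intro}
One parameter-free first-order formula $\Int(x)$ defines $\ZZ$ in every ring of algebraic integers $A\subseteq\Qtr(i)$.
Hence every such ring has undecidable first-order theory.
\end{theorem}

\subsection{Defining finite sets of integers}
All of the arithmetic is in the next result.

\begin{theorem}[Theorem~\ref{thm:finite}]\label{thm:finite_intro}
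For each finite set $S\subseteq\ZZ$ there are positive integers $a,b,k$ such that, in every ring of algebraic integers $A\subseteq\Qtr(i)$,
\[
S=\{x\in A : (3x+1)^2+1 \text{ divides } a,\text{ and } (3x+1)^2+k^2\text{ divides } b\}.
\]
\end{theorem}

Here is the idea, with $y=3x+1$.
The first condition bounds the height of $y$, and so it bounds the normalized norm of $\prod_{s\in S}((3s+1)^2-y^2)$.
The second condition makes this product a multiple of $y^2+k^2$, whose normalized norm is at least $k/2$.
When $k$ is large, the product has to vanish.

\subsection{The methods of Robinson, Denef, Lipshitz and Gy\H{o}ry}
Several parts of the argument are classical.
Defining the integers by induction over a definable family of sets is J.~Robinson's method \cite{Robinson49,Robinson59,Robinson62}.
For a number field, she already used divisibility conditions to obtain finite sets \cite{Robinson59}, but her formula depends on the degree of the field.
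Turning a congruence into an equality by a norm bound is a standard device in the study of Hilbert's tenth problem; see Denef and Lipshitz \cite{DL78} and Denef \cite{Denef80}.
Bounding a norm in a CM field from below by the norm of a real part is a technique of Gy\H{o}ry \cite{Gyory75}.
Finally, we exclude $\overline y=-y$ by a congruence modulo $3$, as Springer does for units in \cite[Prop.~3.1]{Springer26}.
Our contribution is to combine these ideas in Theorem~\ref{thm:finite_intro}, where neither the formula nor the parameters depend on the ring.

\subsection{Julia Robinson's conjecture}
Robinson's criterion shows that a totally real ring $\OO_K$ is undecidable if an invariant called its $\JR$-number is infinite or is an attained minimum.
She conjectured that $\OO_K$ is undecidable for every totally real $K$; see \cite{Robinson62} and \cite[Rem.~2.13]{MRS24}.
The criterion cannot cover all cases, because Okazaki \cite{Okazaki26} has constructed fields whose $\JR$-number is finite and not attained.
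Theorem~\ref{thm:main_intro} has no such restriction.

\begin{corollary}\label{cor:JR}
If $L$ is a totally real field, or a totally imaginary quadratic extension of one, then $\OO_L$ has undecidable first-order theory.
\end{corollary}

This proves the conjecture.
It also contains the remaining undecidability results of Springer \cite[Thms.~1.4 and 1.5, and \S7]{Springer26}.

\subsection{Roots of unity}
Although our definition of $\ZZ$ does not pass through the roots of unity, the same comparison of norms gives a short proof of Springer's theorem about them \cite[Thm.~1.2]{Springer26}.
We include it in a final section, on which nothing else depends.

\begin{theorem}[Theorem~\ref{thm:torsion}]
One parameter-free positive-existential formula, with a single quantifier, defines the set of roots of unity in every ring of algebraic integers $A\subseteq\Qtr(i)$.
\end{theorem}

\subsection{AI declaration}
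The arguments and text of this paper were produced by Claude, an AI system.
They have not been refereed or formally verified.

\section{Preliminaries}\label{sec:prelim}

We regard algebraic numbers as complex numbers.
For the rest of the paper, $A$ is an arbitrary subring of $\OO_{\Qtr(i)}$ containing $1$.
Formulas are in the language $\{0,1,+,\cdot\}$, and $u\mid v$ abbreviates $\exists w\,(v=uw)$.
We allow minus signs in polynomial equations, since they can be removed by moving terms to the other side.

The field $\Qtr(i)$ contains all of the fields named in Theorem~\ref{thm:Zab} and Corollary~\ref{cor:JR}.
Indeed, complex conjugation commutes with every automorphism of $\Qab$, so the real and imaginary parts of an element of $\Qab$ are totally real.
Also, a totally imaginary quadratic extension of a totally real field $K$ has the form $K(i\sqrt d)$ with $d$ totally positive, and then $\sqrt d\in\Qtr$.

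Every $y\in\Qtr(i)$ equals $\alpha+\beta i$ with $\alpha,\beta\in\Qtr$.
An embedding $\sigma\colon\Qtr(i)\to\CC$ sends $\alpha$ and $\beta$ to real numbers and $i$ to $\pm i$, so
\begin{equation}\label{eq:CM}
\sigma(y+\overline y)=2\re\sigma(y).
\end{equation}
The same holds for embeddings of $\QQ(y,\overline y)$, since they extend to $\Qtr(i)$.
This is the only property of $\Qtr(i)$ that we use to define $\ZZ$.

For $z$ in a number field $E$, put
\[
\nm{z}:=|N_{E/\QQ}(z)|^{1/[E:\QQ]}.
\]
This is the geometric mean of the numbers $|\sigma(z)|$ over the embeddings $\sigma\colon E\to\CC$.
It is independent of $E$, it is multiplicative, and it is the usual absolute value on $\QQ$.
A nonzero algebraic integer has nonzero integer norm, so it satisfies $\nm z\geq1$.
Thus, for $u,v\in A$,
\begin{equation}\label{eq:div}
u\mid v\ \text{ and }\ v\neq0\quad\Longrightarrow\quad\nm u\leq\nm v.
\end{equation}

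\section{Existential formulas and finite sets}\label{sec:finite}

We begin with two estimates whose constants do not depend on the degree of $y$.

\begin{lemma}\label{lem:norm}
Let $y\in A$ satisfy $y+\overline y\neq0$, and let $k,t\in\ZZ$ with $k\geq1$. Then
\begin{enumerate}[(a)]
\item $\nm{y^2+k^2}\geq k/2$;
\item $\nm{t^2-y^2}\leq4(t^2+1)\nm{y^2+1}^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $w\in\CC$, both $|w+ik|$ and $|w-ik|$ are at least $|\re w|$.
By the triangle inequality their sum is at least $2k$ and at least $2|w|$, so one of them is at least $\max(k,|w|)$.
Hence
\[
2\,|w^2+k^2|\geq|2\re w|\cdot\max(k,|w|).
\]
Put $w=\sigma(y)$ and take geometric means over the embeddings $\sigma$ of $\QQ(y,\overline y)$.
If $H_k$ denotes the geometric mean of the numbers $\max(k,|\sigma(y)|)$, then \eqref{eq:CM} gives
\[
2\nm{y^2+k^2}\geq\nm{y+\overline y}\,H_k\geq H_k,
\]
because $y+\overline y$ is a nonzero algebraic integer.
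Since $H_k\geq k$, this proves (a).
For (b), the inequality $|t^2-w^2|\leq(t^2+1)\max(1,|w|)^2$ gives $\nm{t^2-y^2}\leq(t^2+1)H_1^2$, and we have just shown that $H_1\leq2\nm{y^2+1}$.
\end{proof}

Now define the positive-existential formula
\[
\Fin(x;a,b,k)\iffdef\bigl((3x+1)^2+1\bigr)\mid a\ \wedge\ \bigl((3x+1)^2+k^2\bigr)\mid b.
\]

\begin{theorem}\label{thm:finite}
For each finite set $S\subseteq\ZZ$ there are positive integers $a,b,k$, depending only on $S$, such that $\Fin(x;a,b,k)$ defines $S$ in $A$.
\end{theorem}
\begin{proof}
Let $n=\#S$ and $P(X)=\prod_{s\in S}\bigl((3s+1)^2+X\bigr)$, and set
\[
a=P(1),\qquad k=(2a)^{2n+1}+1,\qquad b=P(k^2).
\]
Every element of $S$ satisfies the formula, by the definition of $P$.

Conversely, let $x\in A$ satisfy it, and put $y=3x+1$.
Then $y+\overline y=3(x+\overline x)+2$ is nonzero, since $-2/3$ is not an algebraic integer.
The first divisibility and \eqref{eq:div} give $\nm{y^2+1}\leq a$.
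Applying Lemma~\ref{lem:norm}(b) to each factor of $P(-y^2)$, and then Lemma~\ref{lem:norm}(a), we obtain
\[
\nm{P(-y^2)}\leq(4a^2)^nP(1)=\tfrac12(2a)^{2n+1}<\tfrac12k\leq\nm{y^2+k^2}.
\]
On the other hand, $-y^2\equiv k^2$ modulo $y^2+k^2$, so the second divisibility gives
\[
P(-y^2)\equiv P(k^2)=b\equiv0\pmod{y^2+k^2}.
\]
By \eqref{eq:div}, the last two displays force $P(-y^2)=0$.
Thus $3x+1=\pm(3s+1)$ for some $s\in S$.
The minus sign would give $x+s=-2/3$, which is impossible, so $x=s$.
\end{proof}

\section{Following Robinson's method for definability}\label{sec:main}

To recognize a nonzero integer $x$, we count upward from $1$ until we reach a multiple of $x$, and ask whether we have met $x$ or $-x$.
Write ${\bf c}=(a,b,k)$ and define
\begin{align*}
\Ind(x;{\bf c})&\iffdef\Fin(1;{\bf c})\wedge\forall u\,\bigl[(\Fin(u;{\bf c})\wedge x\nmid u)\to\Fin(u+1;{\bf c})\bigr];\\
\Int(x)&\iffdef x=0\ \vee\ \forall{\bf c}\,\bigl[\Ind(x;{\bf c})\to(\Fin(x;{\bf c})\vee\Fin(-x;{\bf c}))\bigr].
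\end{align*}

\begin{theorem}\label{thm:main}
The formula $\Int(x)$ defines $\ZZ$ in every ring of algebraic integers $A\subseteq\Qtr(i)$.
Hence every such ring has undecidable first-order theory.
\end{theorem}
\begin{proof}
Since $\Int(0)$ holds, we only need to consider $x\neq0$.

Suppose that $x\in\ZZ$, and let ${\bf c}\in A^3$ be any triple satisfying $\Ind(x;{\bf c})$.
For an integer $u$ with $1\leq u<|x|$, the rational number $u/x$ is not an algebraic integer, so $x\nmid u$ in $A$.
By induction, $\Fin(u;{\bf c})$ holds for $u=1,\dots,|x|$.
Therefore $\Int(x)$ holds.

Suppose that $x\in A\setminus\ZZ$, and let $m\geq1$ be the absolute value of the constant term of its minimal polynomial.
Then $x$ divides $m$ in $\ZZ[x]\subseteq A$.
By Theorem~\ref{thm:finite}, there is a triple ${\bf c}$ for which $\Fin(u;{\bf c})$ defines $\{1,\dots,m\}$.
The only element of this set whose successor lies outside it is $m$, and $x\mid m$, so $\Ind(x;{\bf c})$ holds.
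The set contains neither $x$ nor $-x$, so $\Int(x)$ fails.

Finally, a sentence is true in $\ZZ$ exactly when its relativization to $\Int$ is true in $A$.
The theory of $\ZZ$ is undecidable \cite{TMR53}, so the theory of $A$ is undecidable as well.
\end{proof}

Taking $A=\Zab$ proves Theorem~\ref{thm:Zab}.
Taking $A=\OO_L$ proves Corollary~\ref{cor:JR}, and also \cite[Thm.~1.3]{Springer26} with one formula for all $D$.

\begin{remark}
In prenex form, $\Int$ has quantifier blocks $\forall\exists\forall$.
This is one block more than in the formula of \cite{MRS24} and in the formula that Springer derives from it for $\Zab$.
We make no claim about existential definitions of $\ZZ$, or about the theory of the field $\Qab$.
\end{remark}

\section{Recovering the torsion subgroup of units}\label{sec:torsion}

This supplement uses two textbook facts.
The first is Kronecker's theorem: an algebraic integer whose conjugates all have absolute value $1$ is a root of unity \cite[Lem.~1.6]{Washington}.
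The second is that $1-\zeta$ is a unit whenever $\zeta$ is a root of unity whose order has at least two distinct prime factors \cite[Prop.~2.8]{Washington}.
As in \cite[\S4.1]{Springer26}, we avoid prime-power orders by multiplying by an auxiliary root of unity.
With $\Phi_{30}$ the $30$-th cyclotomic polynomial, define
\[
\Tor(z)\iffdef\exists v\,\bigl(vz(z^4-1)=1\ \vee\ vz\,\Phi_{30}(z^4)=1\bigr).
\]

\begin{theorem}\label{thm:torsion}
An element $z\in A$ satisfies $\Tor(z)$ if and only if it is a root of unity.
\end{theorem}
\begin{proof}
In this proof, ``unit'' means unit of $\OO_{\Qtr(i)}$, a ring which contains all roots of unity.
A unit lying in $A$ is invertible in $A$, because its minimal polynomial has constant term $\pm1$.

Let $z$ be a root of unity, and let $n$ be the order of $z^4$.
If $n$ has two distinct prime factors, then $z^4-1$ is a unit.
Otherwise, at least two of the primes $2,3,5$ do not divide $n$.
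These primes divide the order of $z^4/\theta$ for each primitive $30$-th root of unity $\theta$, so $\Phi_{30}(z^4)=\prod_\theta(z^4-\theta)$ is a unit.
In both cases $\Tor(z)$ holds.

Conversely, $\Tor(z)$ implies that $z\neq0$ and that $z^4-\eta^4$ is a unit for some root of unity $\eta$.
Put $y=z/\eta$.
The nonzero numbers $y$ and $y/i$ cannot both be purely imaginary, so after replacing $\eta$ by $i\eta$ if necessary, we have $y+\overline y\neq0$.
Also, $y^2+1$ is a unit, since it divides the unit $y^4-1$.
For every $w\in\CC$, we have
\[
|w^2+1|^2=(2\re w)^2+(|w|^2-1)^2.
\]
By \eqref{eq:CM}, this gives $|\sigma(y^2+1)|\geq|\sigma(y+\overline y)|>0$ for every embedding $\sigma$ of $\QQ(y,\overline y)$, and the first inequality is strict unless $|\sigma(y)|=1$.
But $\nm{y^2+1}=1\leq\nm{y+\overline y}$, so it is never strict.
By Kronecker's theorem, $y$ is a root of unity, and so is $z=\eta y$.
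\end{proof}

\end{document}
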